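\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\pa{\partial}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\cT{\mathcal T}
\def\fS{\mathfrak S}
\def\dv{\operatorname{div}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}}

\begin{document}

\title[Blow up for supercritical defocusing NLS]{On blow up for every energy supercritical defocusing nonlinear Schr\"odinger equation with odd power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing equation
$$i\pa_tu+\Delta u-u|u|^{p-1}=0$$
on $\R^d$, with $p$ odd, has Schwartz solutions which blow up in finite time whenever it is energy supercritical. This includes the septic equation in dimension three, the quintic equation in dimension four and the cubic equation in dimension five. The energy critical exponent is therefore the exact threshold for global regularity. The singularity is produced by a {\em resonant cascade}: two beams transfer energy, through a long chain of four wave interactions, to two much faster and smaller copies of themselves. We build the cascade up to a smooth error, and remove the error with high frequency pulses placed in the initial data.
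\end{abstract}

\maketitle

\section{Introduction}

Let $p\ge3$ be an odd integer. This paper determines the pairs $(d,p)$ for which all smooth and localized solutions of
\begin{equation}\label{nls}
i\pa_tu+\Delta u-u|u|^{p-1}=0,\qquad u_{|t=0}=u_0,\qquad u:[0,T)\times\R^d\to\mathbb C,
\end{equation}
are global.

\subsection{Local theory and scaling}
Data in the Schwartz class $\mathcal S$ generate a unique maximal solution in $C([0,T),\mathcal S)$, which continues as long as it is bounded. The mass $\int|u|^2$ and the energy $\int\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}$ are conserved. The scale invariant Sobolev exponent is
$$s_c=\frac d2-\frac2{p-1},$$
and the equation is energy supercritical when $s_c>1$.

\subsection{Known dynamics}

\noindent{\bf The range $s_c\le1$}. All solutions are global. This is due to Ginibre and Velo \cite{GV} for $s_c<1$. For the critical pairs $(3,5)$ and $(4,3)$ it was proved in \cite{CKSTT1,RV}, after Bourgain's work on radial data \cite{Bo1}.

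\medskip\noindent{\bf The range $s_c>1$}. Bourgain \cite{Bo2} conjectured that global existence persists, and conditional results were obtained under a bound on the critical norm, see \cite{KV}. Tao \cite{Tao} constructed blow up in the whole supercritical range for certain {\em systems}, with a tailored potential and a smooth force.

For the scalar equation, the conjecture was disproved by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for
$$(d,p)\in\{(5,9),(6,5),(8,3),(9,3)\},$$
by means of imploding solutions of the compressible Euler equations. A non radial version for $(8,3)$ is in \cite{CGSS}. Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} found self similar blow up for
$$(d,p)\in\{(3,27),(4,9),(5,7)\}$$
with computer assistance. Stable self similar blow up on $\mathbb T^{12}$ for a large power is obtained in \cite{O}. For the wave equation, see \cite{CIP,SWZ}.

These results on \eqref{nls} rest on a self similar profile, and such profiles have been found only at some distance from the critical exponent. They leave open the possibility that global regularity extends to part of the supercritical range.

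\subsection{Statement of the result}

\begin{theorem}[Blow up in the whole supercritical range]\label{main}
Let $d\ge3$ and let $p>1+\frac4{d-2}$ be odd. There is $\nu_0>0$ such that for every $0<\nu<\nu_0$, some $u_0\in\mathcal S(\R^d)$ generates a solution of \eqref{nls} which blows up at a finite time $T$, with
\begin{equation}\label{rate}
C^{-1}(T-t)^{-\frac{1+\nu}{p-1}}\le\|u(t)\|_{L^\infty}\le C(T-t)^{-\frac{1+\nu}{p-1}}.
\end{equation}
Outside any neighborhood of the origin, $u$ and its derivatives remain bounded.
\end{theorem}

Together with \cite{GV,CKSTT1,RV}, this gives a dichotomy.

\begin{corollary}
Let $d\ge1$ and let $p\ge3$ be odd. All Schwartz solutions of \eqref{nls} are global if and only if $s_c\le1$.
\end{corollary}

\noindent{\bf Comments on the result.}

\medskip\noindent{\em 1. The mechanism}. Two counterpropagating beams, the pumps, create two light beams. Each light beam scatters about $K^2$ times, alternately off either pump, and reaches $K$ times their speed. The fraction of the energy which can be transferred in this way does not decrease with $K$. The two fast beams are the pumps of the next generation, and they need only a fraction $K^{-2(s_c-1)}$. This comparison, made in \eqref{super}, is our only use of $s_c>1$. The proof involves no computer assistance.

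\medskip\noindent{\em 2. Blow up speed}. The solutions are not radial and are faster than self similar. Their exponents fill an interval, whereas those of \cite{MRRS} form a discrete sequence. We make no claim of stability.

\medskip\noindent{\em 3. Origin of the ideas}. Energy transfer along resonant rectangles comes from \cite{CKSTT2}, and the multiphase expansion is that of weakly nonlinear geometric optics \cite{CDS}. Acceleration by repeated collisions goes back to Fermi \cite{F}. Our elementary interaction is related to parametric amplification in an inhomogeneous medium \cite{Ro} and to adiabatic frequency conversion \cite{PA}. Cascades in which each scale amplifies a tiny seed of the next appear in fluid mechanics in \cite{CM}. Acting on low frequencies through high frequency oscillations is familiar from control theory \cite{AS} and convex integration \cite{DS}. Solving backwards from the singular time by compactness is due to Merle \cite{M}.

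\medskip
Section \ref{s2} introduces the renormalization and states the properties of the profile, which is built in section \ref{s3}. Section \ref{s4} corrects one generation to all orders, and section \ref{s5} glues the generations. Section \ref{s6} removes the error and proves Theorem \ref{main}.

\subsection*{Notations}
After a dilation of space, the equation is
\begin{equation}\label{nls2}
i\pa_tu+\tfrac12\Delta u=\cN(u),\qquad\cN(u)=|u|^{p-1}u.
\end{equation}
We write $z=(x,y)\in\R^2\times\R^{d-2}$, fix a unit vector $e\in\R^{d-2}$, and put $\ell=\frac{p+1}2$. Divergences are taken in space-time. We write $a\asymp b$ for $a\lesssim b\lesssim a$, and $O(h^\infty)$ for a quantity which is $O(h^M)$ for every $M$.

\section{Renormalization, cascade profile and strategy of the proof}\label{s2}

\subsection{Renormalization}
Given $K\gg1$, $\mu\in[2^{-1/6},1)$ and a rotation $\mathcal O$ of $\R^2$, set
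$$\tau=\frac2{K^2},\qquad\omega=\Big(\frac\tau{\mu^3}\Big)^{\frac12},\qquad\Lambda=(\tau\mu^2)^{-\frac1{p-1}},$$
\begin{equation}\label{S}
\fS(t,x,y)=(\tau t,\ \tau K\mathcal Ox,\ 4e+\omega y).
\end{equation}
The fixed point of $\fS$ is $(0,0,y_\infty)$, where $y_\infty=\frac{4e}{1-\omega}$. Equation \eqref{nls2} for $u$ is equivalent to the following equation for $u_n=\Lambda^{-n}u\circ\fS^n$:
\begin{equation}\label{ren}
i\pa_tu_n+\frac\varepsilon2\Delta_xu_n+\frac{h^3}2\Delta_yu_n=h^{-2}\cN(u_n),\qquad h=\mu^n,\quad\varepsilon=2^{-n}\le h^6.
\end{equation}
Generation $n$ lives on $-1\le t\le0$ in these variables. The next one starts at $t=-\tau$.

\subsection{Waves and gates}
Let $J$ be a large even integer. Let $\mathbb L$ be the free abelian group on the symbols $P^+,P^-$ (the {\em pumps}) and $F_j^\pm$, $1\le j\le J$. Let $\mathbb M\subset\mathbb L$ be the set of elements whose coordinates sum to $1$. Put $F_0^\pm=P^+$, and $P_j=P^+$ for even $j$, $P_j=P^-$ for odd $j$.

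A {\em gate} is a pair $g=(j,\pm)$ with $1\le j\le J$. Its {\em parents} are $g'=F_{j-1}^\pm$ and $g''=P_j$. Its {\em children} are
$$F_g=F_j^\pm\qquad\text{and the {\em idler}}\qquad I_g=g'+g''-F_g.$$
The pumps and all the children form the set $\cR\subset\mathbb M$ of {\em waves}. We call $F_J^\pm$ the {\em outputs}.

We choose velocities through an additive map $\xi:\mathbb L\to\R^2$ such that
\begin{equation}\label{rect}
(\xi_{F_g}-\xi_{g'})\cdot(\xi_{F_g}-\xi_{g''})=0\quad\text{for every gate}.
\end{equation}
Let $\Omega:\mathbb L\to\R$ be additive and equal to $\frac12|\xi|^2$ on the generators. Set
$$R_m=\tfrac12|\xi_m|^2-\Omega_m,\qquad V_m=\pa_t+\xi_m\cdot\nabla_x,\qquad E_m(\psi)=-V_m\psi-\tfrac12|\nabla_y\psi|^2.$$
In complex notation, \eqref{rect} means $\xi_{F_g}=\frac12(\xi_{g'}+\xi_{g''})+\frac12e^{i\alpha_g}(\xi_{g'}-\xi_{g''})$. Once $\xi_{P^\pm}=(0,\pm1)$ is fixed, the configurations are thus parametrized by $(\alpha_g)\in\mathbb T^{2J}$.

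\begin{lemma}[Generic resonances]\label{generic}
For almost every $(\alpha_g)$, we have $\{m\in\mathbb M:R_m=0\}=\cR$.
\end{lemma}

\begin{proof}
By \eqref{rect}, $R_m=0$ on $\cR$. Each $R_m$ is analytic in the angles, so it suffices to show that $R_m\equiv0$ implies $m\in\cR$. If $m=sP^++(1-s)P^-$, then $R_m=2s(s-1)$.

Otherwise write $m=sF_g+m'$, where $s\ne0$ is the coordinate on $F_g$ and $j$ is maximal. Write $\xi_{F_g}=c+\zeta$ with $c=\frac12(\xi_{g'}+\xi_{g''})$. The part of $R_m$ which depends on $\alpha_g$ is $s\,\zeta\cdot(\xi_{m'}-(1-s)c)$. Hence $\xi_{m'}\equiv(1-s)c$. The velocities of the generators are affinely independent as functions of the angles, because each $F_g$ brings a new angle. Therefore $m'=\frac{1-s}2(g'+g'')$, and $2R_m=(s^2-1)|\zeta|^2$. This forces $m=F_g$ or $m=I_g$.
\end{proof}

\subsection{The cascade profile}
The gate $g=(j,\pm)$ will lie in the level set $\sigma=\sigma_g:=\sigma_j$ of a function $\sigma(t,z)$, with $\sigma_1<\dots<\sigma_J$. Off these levels, we call {\em free} the pumps, the $F_g$ with $\sigma>\sigma_g$ and the $I_g$ with $\sigma<\sigma_g$. The other child of each gate is {\em virtual}. At each point the free waves form a basis of $\mathbb L$.

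For densities $n=(n_k)_{k\in\cR}$, define
$$H(n)=\frac1\ell\int_{\mathbb T^{2J+2}}\Big|\sum_{k\in\cR}\sqrt{n_k}\,e^{ik\cdot\theta}\Big|^{2\ell}d\theta,$$
where the measure has mass one.

\begin{proposition}[Existence of the profile]\label{profile}
Assume $s_c>1$. There are $J$, $K\gg1$, $\mathcal O$ and velocities satisfying \eqref{rect} and the conclusion of Lemma \ref{generic}, such that for all but finitely many $\mu$ the following objects exist on $[-1,0]\times\R^d$.

\noindent{\em 1. Gates}. The function $\sigma$ is smooth and $(\sigma,t,x_1,y)$ are coordinates. There are disjoint compact sets $\Gamma_g\subset\{\sigma=\sigma_g,\ |t+\frac12|<\frac1{100}\}$.

\noindent{\em 2. Rays}. Each wave $k$ has a compact tube $\cT_k$ and a phase $\psi_k$, which is smooth and solves $E_k(\psi_k)=0$ near $\cT_k$. The tube consists of integral curves of $X_k=V_k+\nabla_y\psi_k\cdot\nabla_y$. These rays start at $t=-1$ for pumps and on $\Gamma_g$ for the children of $g$, and end at $t=0$. The function $\beta_k=X_k\sigma$ does not vanish, and $\beta_{F_g}>0>\beta_{I_g}$.

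\noindent{\em 3. Weights}. There are smooth $\chi_k\in[0,1]$, constant on rays and vanishing on those which miss $\cT_k$, with $|\pa^\alpha\chi_k|\lesssim\chi_k^{1-\kappa}$ for all $\alpha$ and $\kappa>0$. The weights of the two children agree on $\Gamma_g$. Those of the parents equal $1$ near $\Gamma_g$.

\noindent{\em 4. Detuning}. Near $\Gamma_g$, the function
$$\Phi_g=\psi_{g'}+\psi_{g''}-\psi_{F_g}-\psi_{I_g}$$
is $(\sigma-\sigma_g)^2$ times a smooth positive function. If $k$ is the virtual child of $g$ and $k=\sum c_ll$ is its expansion in free waves, then $E_k(\sum c_l\psi_l)\gtrsim|\sigma-\sigma_g|$ on $\bigcap_{c_l\ne0}\cT_l$.

\noindent{\em 5. Densities}. A free wave has density $n_k=\chi_k^2(a_k^0)^2$ with $a_k^0>0$ on $\cT_k$, and a virtual wave has density $0$. Off the gates, $a_k^0$ is smooth and $\dv(n_kX_k)=0$. It is smooth up to each gate from either side. As $\sigma$ increases through $\Gamma_g$, the flux $\beta_kn_k$ jumps by $\mathsf f_g$ for both children and by $-\mathsf f_g$ for both parents, where $\mathsf f_g=\beta_{F_g}n_{F_g}|_{\sigma=\sigma_g+0}$. The other densities are smooth across $\Gamma_g$.

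\noindent{\em 6. Concavity}. At a point of $\Gamma_g$, let $n(s)$, $0\le s\le\mathsf f_g$, be the affine interpolation from the densities below the gate to those above it. Then $\frac{d^2}{ds^2}H(n(s))<0$ on $(0,\mathsf f_g)$.

\noindent{\em 7. Reproduction}. We have $a^0_{P^\pm}=1$ at $t=-1$, $a^0_{F_J^\pm}=\Lambda$ at $t=-\tau$, and
$$\xi_{F_J^\pm}=K\mathcal O\xi_{P^\pm},\qquad\psi_{F_J^\pm}\circ\fS=\mu^{-3}\psi_{P^\pm},\qquad\chi_{F_J^\pm}\circ\fS=\chi_{P^\pm}.$$

\noindent{\em 8. Separation}. All tubes lie in $\{|y|<10,\ y\ne y_\infty\}$. For $t\ge-\tau$, the outputs lie in $\{y\cdot e>3\}$ and all other tubes lie in $\{y\cdot e<2\}$.
\end{proposition}

\subsection{Strategy of the proof}

\step1 Geometry. A wave $k$ stands for $\sqrt{n_k}\exp\big(i(\xi_k\cdot x-\Omega_kt)/\varepsilon+i\psi_k/h^3\big)$. Because of the phases $\psi_k$, each rectangle is resonant only on a hypersurface. To leading order the dynamics is therefore free transport with prescribed jumps, and Proposition \ref{profile} is elementary.

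\step2 Transition layers. Each jump is resolved by a layer of width $h$. The two children leave the gate on opposite sides, and one turns adiabatically into the other across the layer. Concavity makes this transition non degenerate, so that the expansion can be continued to all orders.

\step3 Removal of the error. Gluing the generations gives a blow up solution up to an error which vanishes to infinite order at the singular time. The available bound on the linearized flow is $\exp(|t|^{-c})$, so this does not suffice. However, the non self adjoint part of the linearized operator can be cancelled by a real potential as small as the perturbation itself. We produce this potential with very fast pulses, small enough to be part of Schwartz data.

\section{Construction of the profile}\label{s3}

We prove Proposition \ref{profile}. Steps 1 to 5 treat a symmetric model with flat gates, and steps 6 and 7 perturb it. Until the end of the proof we allow a drift in \eqref{S}: the $x$ component of $\fS$ is $\tau(t\xi_c+K\mathcal Ox)$, where $\xi_c,K,\mathcal O$ are defined by
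$$\xi_{F_J^\pm}=\xi_c+K\mathcal O\xi_{P^\pm}.$$
In steps 1 to 5, implicit constants depend only on $d$ and $p$.

\step1 Velocities. Let $W=10^4$. Take $\xi_{P^\pm}=(0,\pm1)$ and $\xi_{F_j^\pm}=(\pm v_j,v_j')$, where $v_j'=\frac15$ for odd $j$, $v'_j=\frac65$ for even $j<J$, and $v_J'=W$. Then \eqref{rect} holds if $v_1=\frac{\sqrt{24}}5$ and $v_j$ is the larger root of
$$v_j(v_j-v_{j-1})=\begin{cases}-\frac15,&j<J\text{ even},\\ \frac65,&j\ge3\text{ odd},\\-(W-\frac15)(W-1),&j=J.\end{cases}$$
By induction, $v_j\ge0.67$ for even $j<J$ and $v_j\ge1.48$ for odd $j\ge3$. For $1<j<J$ the idler has velocity $(\pm(v_{j-1}-v_j),0)$, whose square is at most $\frac23$. Since
$$|\xi_{F_g}|^2=|\xi_{g'}|^2+1-|\xi_{I_g}|^2,$$
the squared speed increases by between $\frac13$ and $1$ at each of these gates. For large $J$ the last root is thus real, and
$$K=v_J\asymp\sqrt J,\qquad0<v_j\le K+O(K^{-1}),\qquad\xi_c=(0,W),\qquad\mathcal O(0,1)=(1,0).$$
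Let $\sigma^0=x_2-\frac t{10}$. Then $\beta_k=V_k\sigma^0$ takes the following values:
$$\tfrac9{10},\ -\tfrac{11}{10}\ \text{ for }P^+,P^-;\qquad\tfrac1{10},\ \tfrac{11}{10},\ W-\tfrac1{10}\ \text{ for }F_g;\qquad-\tfrac3{10},\ -\tfrac1{10},\ \tfrac{11}{10}-W\ \text{ for }I_g.$$

\step2 Transverse motion. Let $t_*=\frac\omega\tau-1\asymp K$ and
$$\Theta=-\frac{|y-8e|^2}{2(t_*-t)},\qquad\Theta_c=-\frac{|y-(4+8\omega)e|^2}{2(\tau t_*-t)}.$$
Both solve $\pa_t\psi+\frac12|\nabla_y\psi|^2=0$ for $t\le0$, and $\Theta_c\circ\fS=\mu^{-3}\Theta$.

All waves except the children of the last gates have transverse velocity $\nabla\Theta$. We label these rays by the value $y^\flat$ of $y$ at $t=-1$. For $|y^\flat|\le1$ we have $y=y^\flat+O(K^{-1})$.

The outputs have transverse velocity $\nabla\Theta_c$. The image under $\fS$ of the ray with label $y^\flat$ is
\begin{equation}\label{outray}
y=(4+8\omega)e+(y^\flat-8e)(\tau t_*-t).
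\end{equation}

A last idler born at $(t_0,y_0)$ moves according to
$$y=y_0+(t-t_0)\nabla(2\Theta-\Theta_c)(t_0,y_0).$$
For $t_0$ near $-\frac12$, the Hessian of $2\Theta-\Theta_c$ is positive. Moreover $(t,x)$ determines $t_0$, since the ray starts on a level of $\sigma^0$. These rays therefore form a smooth tube without caustics.

\step3 Gates and weights. All bumps below are the usual ones built from $e^{-1/s}$, so they satisfy the derivative bound of item 3. Let $\chi_{P^\pm}$ be a product of bumps supported in
$$|x_1|\le2K,\qquad|x_2\mp t|\le4W,\qquad|y^\flat|\le1,$$
and equal to $1$ on the $\frac9{10}$ dilate of this set. Define the weights of the outputs by item 7, and extend them backwards along rays. We describe the gates $(j,+)$. The others are their images under $x_1\mapsto-x_1$.

Put $\sigma_J=-\frac12(W-\frac1{10})$, $t_J=-\frac12$ and $x_{1,J}=-\frac K2$. Define points $(t_j,x_{1,j},\sigma_j)$ backwards, by requiring that consecutive ones be joined by a ray of $F_j^+$ and that
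$$t_{j+1}-t_j=10^{-3}J^{-1}\quad(j\text{ even}),\qquad t_{j+1}-t_j=10^{-3}J^{-2}\quad(j\text{ odd}).$$
Let $B_j(\varkappa)\subset\{\sigma^0=\sigma_j\}$ be the set where
$$t=t_j+s,\quad x_1=x_{1,j}+Ks+r,\qquad|s|\le\frac\varkappa{2000},\quad|r|\le\frac{8W\varkappa}K,\quad|y^\flat|\le\frac{3\varkappa}5.$$
The rays of $F_j^+$ carry $B_j(\varkappa)$ onto $B_{j+1}(\varkappa)$.

The tube of $F_J^+$ satisfies $|x_1-Kt|\le8W/K$ and $|x_2-Wt|\le4$. It thus meets $\sigma^0=\sigma_J$ at times $|t+\frac12|\le4/(W-\frac1{10})$, at which \eqref{outray} gives $|y|\le0.51$. This section is $\Gamma_{(J,+)}$, and it lies in $B_J(1)$.

Choose $\frac54>\varkappa_1>\dots>\varkappa_J=1$. For $j<J$, let $\Gamma_{(j,+)}=B_j(\varkappa_j)$. Take as weight of both children a product of bumps supported in this set and equal to $1$ near $B_j(\varkappa_{j+1})$. On all gates $|x_1|\le K$, $|x_2|\le W$ and $|y^\flat|\le\frac34$, so the pump weights equal $1$ nearby. This proves items 1 and 3 in the model.

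We check item 8. By \eqref{outray}, the outputs satisfy $y\cdot e\le4+\omega+7\tau<y_\infty\cdot e$, and $y=4e+O(\omega)$ for $t\ge-\tau$. The last idlers start in $|y|\le1$, move with speed less than $10$, and $y\cdot e$ decreases along their rays. The other tubes lie in $|y|\le1+O(K^{-1})$.

\step4 Densities. We claim that a pump ray meets $O(1)$ gates, uniformly in $J$. Since $x_1$ is constant on it, it meets gates of one sign only, say $+$. The quantity
$$\mathcal I=x_1-K\big(t-\sigma^0/\beta_{P^\pm}\big)$$
is constant on the ray. On $\Gamma_{(j,+)}$ it equals $\mathcal I_j+O(K^{-1})$, where
$$\mathcal I_{j+1}-\mathcal I_j=(t_{j+1}-t_j)\big(v_j-K+K\beta_{F_j^+}/\beta_{P^\pm}\big).$$
For even $j$, the last bracket is at least $\frac29K$ for $P^+$ and at most $-\frac K2$ for $P^-$. For odd $j$ the increment is $O(KJ^{-2})$. Hence $\mathcal I_{j+2}-\mathcal I_j$ has a fixed sign and size $\gtrsim K^{-1}$, which proves the claim.

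Along the rays of $\Theta$, densities vary like $\mathcal J(t)=\big(\frac{t_*+1}{t_*-t}\big)^{d-2}=1+O(K^{-1})$. Let $\eta=\eta(d,p)$ be small, and prescribe
$$\mathsf f_g=\eta\Big(1-\frac j{2J}\Big)\mathcal J\chi_{F_g}^2\qquad(j<J).$$
For $j=J$ the flux is dictated by item 7 and the continuity equation:
\begin{equation}\label{super}
\mathsf f_g=\beta_{F_g}\Lambda^2\Big(\frac\omega{\tau t_*-t}\Big)^{d-2}\chi_{F_g}^2\lesssim\tau^{s_c-1}.
\end{equation}
Since $s_c>1$, this is less than $\eta/4$ for large $J$.

The continuity equations and jump conditions now determine all densities. For $j\ge2$, the incoming flux of $g'$ is strictly greater than $\mathsf f_g$, so $a^0_{g'}$ stays positive. By the claim, $(a^0_{P^\pm})^2=1+O(\eta+K^{-1})$. This proves item 5.

\step5 Concavity. The only relation among the waves present at a point of $\Gamma_g$ is $F_g+I_g=g'+g''$. Expanding the power in $H$ gives
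$$H=H_0(n)+H_1(n)\sqrt{n_{g'}n_{g''}n_{F_g}n_{I_g}}.$$
Here $H_0,H_1$ are homogeneous polynomials of degrees $\ell$ and $\ell-2$, with nonnegative coefficients bounded in terms of $p$. Every monomial of degree $\ell-2$ occurs in $H_1$ with coefficient at least $1/\ell$.

Let $\bar n=\sum_kn_k\ge\frac12$. The slopes of $n(s)$ are $0$ or $\pm1/\beta_k$. For $j\ge2$ we have $\beta_{g'}n_{g'}=\mathsf f'-s$ with $\mathsf f_g<\mathsf f'\le2\eta$. Thus $H(n(s))=H_0+G\,Y$, where
$$Y=\sqrt{s(\mathsf f_g-s)(\mathsf f'-s)}\quad(j\ge2),\qquad Y=\sqrt{s(\mathsf f_g-s)}\quad(j=1),$$
$$G\gtrsim\bar n^{\ell-2},\qquad|G'|+|G''|+|H_0''|\lesssim\bar n^{\ell-2}.$$
Put $q_1=1/s$ and $q_2=1/(\mathsf f_g-s)$. Put $q_3=1/(\mathsf f'-s)$ if $j\ge2$, and $q_3=0$ if $j=1$. Then $q_1,q_2\ge\frac1{2\eta}$, $q_3\le q_2$, and
$$\frac{2Y'}Y=q_1-q_2-q_3,\qquad-\frac{4Y''}Y=q_1^2+2q_1(q_2+q_3)+(q_2-q_3)^2\ge q_1(q_1+2q_2).$$
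Since $Yq_1q_2\ge\sqrt{q_1}$, we obtain $1+Y+|Y'|\lesssim\sqrt\eta\,(-Y'')$. Item 6 follows for $\eta$ small independently of $J$. We now fix $\eta$, and then $J$.

\step6 Planar phases. The inclusions and inequalities used above persist under a small change of the velocities, and under a $C^2$ small change of $\sigma^0$ near the last gates. We keep the levels $\sigma_j$, and the sets $\Gamma_g$ with their weights for $j<J$.

We perturb the angles so that Lemma \ref{generic} applies. We also require that neither child of $(j+1,\pm)$ has its velocity on the line through the velocities of the children of $(j,\pm)$. This is generic, since the former velocities run over a circle.

We claim that for all but finitely many $\mu$, there are polynomials $Q_k(t,x)$ of degree at most two with
\begin{equation}\label{chirp}
V_kQ_k=0,\qquad Q_{g'}+Q_{g''}-Q_{F_g}-Q_{I_g}=c_g(\sigma^0-\sigma_g)^2,\qquad Q_{P^\pm}=\mu^3Q_{F_J^\pm}\circ\fS,
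\end{equation}
and $c_g=1$ for every gate.

Given the polynomials of the parents, the first two conditions force
$$c_g=\frac{V_{F_g}V_{I_g}(Q_{g'}+Q_{g''})}{2\beta_{F_g}\beta_{I_g}}.$$
With this value they can be solved, as is clear in linear coordinates where $V_{F_g},V_{I_g}$ are coordinate derivatives. Fix a solution depending linearly on the parents. We may add $s_gl_g^2$ to $Q_{F_g}$ and subtract it from $Q_{I_g}$, where $l_g\ne0$ is a linear form annihilated by $V_{F_g}$ and $V_{I_g}$.

The last condition in \eqref{chirp} is then a linear equation $\mathbf Q=\mu^3(M_1\mathbf Q+M_2s)$ for $\mathbf Q=(Q_{P^+},Q_{P^-})$. Solving it gives a square matrix $(s_g)\mapsto(c_g)$ which is rational in $\mu$. It suffices to show that its determinant is not identically zero.

Divide the rows $(1,\pm)$ by $\mu^3$ and let $\mu\to0$. The block sending $(s_{(j,\pm)})_{j<J}$ to $(c_{(j,\pm)})_{j>1}$ becomes triangular. Its diagonal does not vanish, by the condition on lines. In the limit these rows do not involve $s_{(J,\pm)}$.

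There remains the block sending $s_{(J,\pm)}$ to $\mu^{-3}c_{(1,\pm)}$. In the model, the spatial gradient of $l_{(J,\pm)}\circ\fS$ is proportional to $(1,\pm\gamma_0)$ with $\gamma_0\asymp K^{-1}$. Up to nonzero factors in rows and columns, the block is
$$\begin{pmatrix}b_+&b_-\\b_-&b_+\end{pmatrix},\qquad b_\pm=\gamma_0^2-(v_1\pm\gamma_0/5)^2.$$
It is invertible, and remains so after a small perturbation. The claim follows.

\step7 The last gates and the detuning. Let $\lambda_0$ be large. Set $\psi_k=\lambda_0Q_k+\Theta_c$ for the outputs, and $\psi_k=\lambda_0Q_k+\Theta$ for all other waves except the last idlers. Then $\Phi_g=\lambda_0(\sigma^0-\sigma_g)^2$ for $j<J$.

Let $g=(J,\pm)$, $I=I_g$ and $\psi=\psi_{g'}+\psi_{g''}-\psi_{F_g}$. We compute
\begin{equation}\label{last}
E_I(\psi)=2\lambda_0|V_I\sigma^0|\,(\sigma^0-\sigma_J)-|\nabla_y(\Theta-\Theta_c)|^2.
\end{equation}
Near this gate, define
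$$\sigma=\sigma^0-\frac{|\nabla_y(\Theta-\Theta_c)|^2}{2\lambda_0|V_I\sigma^0|}.$$
With a fixed cutoff, let $\sigma=\sigma^0$ outside small neighborhoods of the last gates. Then $E_I(\psi)=0$ on $\sigma=\sigma_J$ near $\Gamma_g$.

Let $\psi_I$ solve $E_I(\psi_I)=0$ with the same value and gradient as $\psi$ on this non characteristic surface. As $\lambda_0\to\infty$ its rays converge smoothly to those of step 2, so $\psi_I$ is smooth near its whole tube. The function $\Phi_g$ vanishes to second order on the gate. It equals $\lambda_0(\sigma^0-\sigma_J)^2+O(1)$, with a remainder bounded in every $C^k$. This gives the first part of item 4.

A virtual idler expands as $g'+g''-F_g$. Its detuning is $-V_{I_g}\Phi_g$ for $j<J$, and is given by \eqref{last} for $j=J$. In both cases it is $\gtrsim\sigma-\sigma_g$.

For a virtual $F_j^\pm$, the expansion in free waves has phase $\psi_{F_j^\pm}+\sum_i\Phi_{(i,\pm)}$, summed over the $i\le j$ with $\sigma_i>\sigma$. Its detuning is
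$$2\lambda_0\beta_{F_j^\pm}\sum_i(\sigma_i-\sigma),$$
up to a relative error $O(\lambda_0^{-1})$ if $j=J$. All terms are positive, and item 4 follows.

Finally, let $\xi_*$ be the fixed point of $\xi\mapsto\xi_c+K\mathcal O\xi$. The Galilean change $x\mapsto x-t\xi_*$, $\xi_m\mapsto\xi_m-\xi_*$ preserves $R_m$ on $\mathbb M$ and removes the drift from $\fS$. Proposition \ref{profile} is proved.\qed

\section{Correction of one generation to all orders}\label{s4}

Constants may now depend on the profile. For use in section \ref{s6}, we add $h^{-2}\gamma|u_n|^{p-3}u_n$ to the right hand side of \eqref{ren}. Here $\gamma(t,y)$ is real and, near the tubes,
\begin{equation}\label{gamma}
|\pa_t^j\pa_y^\alpha\gamma|\le C_{j,\alpha}\,h\,(h^2+|t|)^{-j}.
\end{equation}
We look for a finite sum
$$u_n=\sum_{m\in\mathbb M}A_me^{i(\xi_m\cdot x-\Omega_mt)/\varepsilon}.$$
The coefficient of the harmonic $m$ in the error, multiplied by $h^2$, is
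\begin{equation}\label{Em}
\cE_m=h^2\Big(iV_m+\frac\varepsilon2\Delta_x+\frac{h^3}2\Delta_y-\frac{R_m}\varepsilon\Big)A_m-\cN_m^{(p)}(A)-\gamma\cN_m^{(p-2)}(A),
\end{equation}
where $\cN_m^{(q)}(A)=\sum_{m^1-m^2+\dots+m^q=m}A_{m^1}\overline{A_{m^2}}\cdots A_{m^q}$.

\begin{proposition}[One generation]\label{onegen}
For every $M$ and $h\le h(M)$ there are smooth $A_m$, indexed by a finite set depending only on $M$ and supported within $O(h)$ of the tubes, such that
$$|(h^3\pa_{t,z})^\alpha A_m|\lesssim_{M,\alpha}1,\qquad|(h^3\pa_{t,z})^\alpha\cE_m|\lesssim_{M,\alpha}h^M,\qquad\sum_m|A_m|\le C,$$
with $C$ independent of $M$, and
\begin{equation}\label{data}
A_k=\chi_ka_k^0e^{i\psi_k/h^3}\quad\text{for }k=P^\pm\text{ at }t=-1,\text{ and for }k=F_J^\pm\text{ at }t=-\tau.
\end{equation}
Near $t=-1$ only combinations of the pumps occur. In $\{t\ge-\tau,\ y\cdot e\ge2\}$ only combinations of the outputs occur. The bounds are uniform in $\gamma$ satisfying \eqref{gamma}.
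\end{proposition}

The rest of this section proves this proposition.

\subsection{Weights and symbols}
A {\em channel} is either a pump or the pair of children of a gate. The {\em layer} of $g$ is the part of $\{|\sigma-\sigma_g|\le h\}$ near $\Gamma_g$. In its layer, both children count as free. Let $\zeta_g=\zeta((\sigma-\sigma_g)/h)$, where $\zeta$ increases smoothly from $0$ on $(-\infty,-1]$ to $1$ on $[1,\infty)$.

Each channel $l$ has a weight $w_l$ and a vector field $Y_l$ with $Y_lw_l=0$ and $Y_l\sigma=1$. Outside its own layer, these are $\chi_k$ and $X_k/\beta_k$ for its free wave $k$. In the layer of $g$, let $\pi_F,\pi_I$ be the projections on $\sigma=\sigma_g$ along the rays of the children, written in the coordinates $(t,x_1,y)$. There we set
$$\pi=\zeta_g\pi_F+(1-\zeta_g)\pi_I,\qquad w_g=\chi_{F_g}\circ\pi,\qquad Y_g\pi=0.$$

Let $(m_l)$ be the coordinates of $m\in\mathbb L$ in the basis of free waves, with each idler replaced by its negative. Put
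$$w_m=\prod_lw_l^{|m_l|}.$$
Across $\sigma=\sigma_g$, only the coordinates of the parents change, and they change by $m_g$. The parents have weight $1$ near $\Gamma_g$, so $w_m$ is smooth. If $m=m^1-m^2+\dots+m^q$, then
\begin{equation}\label{prod}
w_{m^1}\cdots w_{m^q}=w_m\prod_lw_l^{2\nu_l},\qquad\nu_l\in\{0,1,2,\dots\}.
\end{equation}
Moreover $\nu_l\ge1$ if $l$ occurs in some $m^i$ but not in $m$.

On $\{w_m>0\}$, let $\theta_m$ be the combination of the $\psi_k$ given by the expansion of $m$ in free waves. In a layer, interpolate with $\zeta_g$ between the upper and lower expansions. Then $\theta_m$ is additive in $m$. From now on
$$E_k=E_k(\theta_k),\qquad X_k=V_k+\nabla_y\theta_k\cdot\nabla_y,\qquad\beta_k=X_k\sigma.$$
Set
$$\rho_g=h+\operatorname{dist}(\cdot,\Gamma_g),\qquad\rho_0=\min_g\rho_g,\qquad\rho=\min(\rho_0,h^2+|t|).$$
By item 4, $|E_k|\lesssim h$ in the layer where $k$ is a child. Outside that layer, $E_k=0$ if $k$ is free, and $E_k\asymp\rho_g$ if $k$ is the virtual child of $g$.

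In this section, for a function $f$ on $\{w_m>0\}$, the notation $f=O(\mathsf a)$ means that in the coordinates $(\sigma,t,x_1,y)$,
\begin{equation}\label{symb}
|\pa_\sigma^i\pa_t^j\pa_{x_1,y}^\alpha f|\lesssim_{i,j,\alpha,\kappa}\mathsf a\,\rho_0^{-i}(h^2+|t|)^{-j}(hw_m)^{-\kappa}\quad\text{for all }\kappa>0.
\end{equation}
Near a gate we call $\pa_t,\pa_{x_1},\pa_y$ {\em tangential}. They preserve these classes. We use three properties.

\begin{itemize}
\item By item 3, $\nabla\log w_m=O(1)$. If $f=O(1)$, then $w_mf$ extends smoothly by zero.
\item By \eqref{prod}, if $A_m=w_mB_m$ with $B_m=O(1)$, then $w_m^{-1}\cN_m^{(q)}(A)=O(1)$.
\item Solve along $Y_l$ with zero data on the gate of $l$, on $t=-1$ or on $t=-\tau$. If $f=O(1/\rho)$, the solution of $(Y_l+\dv Y_l)\varphi=f$ is $O(1)$. If $Y_l\varphi=O(1)$, then $\nabla_{t,z}\varphi=O(1)$. If $Y_l\varphi=O(h/\rho_0)$, then $\varphi=O(h)$.
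\end{itemize}
For the last property, note that $w_l$ is constant on the curves of $Y_l$, which are transverse to the gates and to $t=0$. Straightening these curves preserves \eqref{symb}, and $\int\rho^{-1}\lesssim|\log h|$ along them.

\subsection{The reduced equations}
We take
$$A_m=w_mB_me^{i(\theta_m+h\phi_m)/h^3},\qquad B_k=a_k+ih^2b_k\ \ (k\in\cR),\qquad B_m=\varepsilon h^{-2}c_m\ \ (m\notin\cR).$$
Here $a_k,b_k,\phi_m$ are real, $\phi_m$ is additive in $m$, and
$$b_{P^\pm}=0,\qquad b_{I_g}=\zeta_gb_g,\qquad b_{F_g}=(1-\zeta_g)b_g.$$
The unknown $\mathcal X=(a,\phi,b,c)$ is {\em admissible} if
$$a_k=O(1),\qquad\nabla_{t,z}\phi_m=O(1),\qquad b_g=O\Big(\frac h{\rho_g\rho}\Big),\qquad c_m=O(1),$$
if $a_k=O(h/\rho_g)$ for the virtual child of $g$, and if only finitely many $c_m$ are nonzero.

Write $\cE_m=w_m\mathsf E_me^{i(\theta_m+h\phi_m)/h^3}$, and $\mathsf E_k=r_k+ih^2\tilde r_k$ for $k\in\cR$. Let $N_m(a)=w_m^{-1}\cN_m^{(p)}((w_ka_k)_{k\in\cR})$. Substitution in \eqref{Em} gives
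\begin{align}
r_k&=(h^{-1}E_k-X_k\phi_k)a_k-N_k(a)+O(h),\label{r}\\
\tilde r_k&=(h^{-1}E_k-X_k\phi_k)b_k-\sum_{k'}L_{kk'}(a)b_{k'}+\frac{(X_k+\frac12\dv X_k)(w_ka_k)}{w_k}+O\Big(\frac h\rho\Big),\label{rt}\\
\mathsf E_m&=-R_mc_m-N_m(a)+O(h)\qquad(m\notin\cR),\label{nr}
\end{align}
with $L_{kk'}=O(1)$. The remainder in \eqref{r} collects the terms
$$h|\nabla_y\phi|^2,\quad h^4\nabla b,\quad h^4b^2,\quad h^5\Delta_yB,$$
the analogous terms with derivatives of $w_k$, and the terms with a factor $\gamma$ or $\varepsilon$. The other remainders arise in the same way, using $\varepsilon\le h^6$ and $\rho\ge h^2$.

Translation invariance on the torus dual to $\mathbb L$ gives the exact conservation laws
\begin{equation}\label{MR}
\sum_mm\,\im(\overline{A_m}\cE_m)=\frac{h^2}2\sum_mm\,\dv\mathbf j_m,
\end{equation}
$$\mathbf j_m=\big(|A_m|^2,\ \xi_m|A_m|^2+\varepsilon\im(\overline{A_m}\nabla_xA_m),\ h^3\im(\overline{A_m}\nabla_yA_m)\big).$$
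For each channel and each gate we define
\begin{equation}\label{C}
C_l=w_l^{-2}\sum_mm_l\dv\mathbf j_m=w_l^{-2}\sum_{k\in\cR}k_l\dv(w_k^2a_k^2X_k)+O\Big(\frac h\rho\Big),
\end{equation}
$$S_g=\zeta_g\tilde r_{I_g}+(1-\zeta_g)\tilde r_{F_g}.$$
In \eqref{C}, the coordinates $m_l$ are interpolated with $\zeta_g$ in a layer.

We say that the residual
$$\mathcal F(\mathcal X)=\big(r_k,\ (\mathsf E_m)_{m\notin\cR},\ C_l,\ S_g\big)$$
has {\em size} $\lambda$ if $r_k,\mathsf E_m=O(\lambda)$ and $C_l,S_g=O(\lambda/\rho)$. It is a polynomial in $\mathcal X$ and its derivatives. Each multilinear term has size $1$ on admissible arguments, and each term of the remainders has size $h$. The same bounds thus hold for differentials.

\subsection{Elementary corrections}
Near $\Gamma_g$ we write $F=F_g$, $I=I_g$ and
$$\cD_g(r)=\frac{r_F}{\beta_Fa_F}+\frac{r_I}{\beta_Ia_I}-\frac{r_{g'}}{\beta_{g'}a_{g'}}-\frac{r_{g''}}{\beta_{g''}a_{g''}}.$$
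Since $\phi$ is additive, its contribution to $\cD_g$ through the main term of \eqref{r} contains only tangential derivatives. Dots denote increments. All increments below vanish at the data \eqref{data}.

\begin{lemma}\label{elem}
Let $\mathcal X$ be admissible, with $a_k\asymp1$ for free waves and $a_k\asymp h/\rho_g$ for the virtual child near $\Gamma_g$. Consider either the residual $\mathcal F(\mathcal X+\dot{\mathcal X})$ or, if $\mathcal F(\mathcal X)$ has size $h$, a linearized residual $\mathbf f+D\mathcal F(\mathcal X)\dot{\mathcal X}$ with $\mathbf f$ of size $1$.

{\em (a)} An admissible $\dot\phi$ makes $r_k=O(h/\rho_0)$ for all free waves.

{\em (b)} Suppose that $r_k=O(h/\rho_0)$ for free waves, that $\cD_g(r)=O(\rho_g)$ near each $\Gamma_g$, and that $C_l=O(h/\rho)$. Then an admissible increment reduces the residual to size $h$.
\end{lemma}

\begin{proof}
\step1 Phases. For each wave, solve $Y_l\dot\phi_k=r_k/(\beta_ka_k)$ along its channel wherever it is free. Take zero data at $t=-1$ for pumps, at $t=-\tau$ for outputs, and on $\Gamma_g$ for the other $F_g$. For the idlers, choose the data so that
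$$\mathsf d=\dot\phi_F+\dot\phi_I-\dot\phi_{g'}-\dot\phi_{g''}$$
vanishes on $\Gamma_g$. In the layer, subtract $(1-\zeta_g)\mathsf d$ from $\dot\phi_F$ and $\zeta_g\mathsf d$ from $\dot\phi_I$. This defines a smooth additive $\dot\phi$. It is admissible because $\mathsf d=O(h)$ in the layer. Outside its own layer, each free wave now has $r_k=O(h)$, which proves (a).

Under the assumptions of (b), $\dot\phi$ and its tangential derivatives are $O(h)$. In the layer, $\pa_\sigma\mathsf d=\cD_g(r)+O(h)=O(h)$, so $\mathsf d=O(h^2)$. Also $X_k/\beta_k-Y_l$ is tangential. Hence the new $r_k$ is $O(h)$ for all free waves, including in the layers. The bound $\cD_g(r)=O(\rho_g)$ persists. It gives $r_k=O(\rho_ga_k)=O(h)$ for the virtual child near $\Gamma_g$.

\step2 Virtual waves. At distance $\gtrsim1$ from its gate, a virtual wave has $E_k\asymp1$. Take $\dot a_k=-hr_k/E_k$ there, with a fixed cutoff. This increment is $O(h)$. It makes $r_k=O(h)$, and changes the other $r_{k'}$ and the $C_l$ by terms of size $h$.

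\step3 The unknowns $b$ and $c$. They affect $r_k$ and $C_l$ only at size $h$. We claim that the coefficient of $b_g$ in $S_g$ is $\asymp\rho_g/h$, up to a relative error $O(h)$. Away from $\Gamma_g$ this is clear from \eqref{rt}.

Near $\Gamma_g$, the other virtual waves are $O(h)$. Without them, the Hamiltonian $H$ at complex amplitudes is $\sum_{\nu\ge0}2H^{(\nu)}\cos\nu\Psi$, where $\Psi=\arg B_F+\arg B_I$. The coefficients satisfy
$$H^{(1)}\asymp w_g^2a_Fa_I,\qquad0\le H^{(\nu)}\lesssim(w_g^2a_Fa_I)^\nu.$$
For $k=F,I$, the nonlinearity contributes $-\frac12w_g^{-2}\pa_\Psi H$ to
$$\im(\overline{B_k}\mathsf E_k)=h^2(a_k\tilde r_k-b_kr_k).$$
We use that $r_k=O(h)$ at the base point; in the nonlinear case this holds after steps 1 and 2. Linearizing in $b$, the coefficient is
$$w_g^{-2}\sum_\nu\nu^2H^{(\nu)}\Big(\frac{\zeta_g}{a_I}+\frac{1-\zeta_g}{a_F}\Big)^2\asymp\frac{\rho_g}h.$$
Division by it gives an admissible $\dot b_g$. The coupling between different gates is $O(1)$. It leaves in $S_g$ an error which exceeds size $h$ only near the other gates, where $\rho_g\asymp1$. A second division removes it. Finally, \eqref{nr} determines $\dot c_m$, since $R_m\ne0$ for $m\notin\cR$.
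\end{proof}

\subsection{The first approximation}
Define limiting phases by $X_k\phi_k^0=-\pa_{n_k}H(n)$ for the free waves, with the densities of item 5. Take zero data for the pumps and the $F_g$ as in step 1 above, and impose additivity on $\Gamma_g$ for the idlers. These functions are continuous and piecewise smooth.

Near $\Gamma_g$, the jump conditions say that the following fluxes of the profile are also continuous:
$$f=\beta_F(a_F^0)^2-\beta_I(a_I^0)^2,\qquad f_k=\beta_kn_k+\beta_Fn_F\quad(k=g',g'').$$
Here $a^0=0$ for a virtual wave. We mollify $\phi^0,f,f_k$ in $\sigma$ at scale $h$ near $\Gamma_g$, keeping their names. We then introduce a mixing angle $\vartheta\in(0,\frac\pi2)$ by
\begin{equation}\label{mix}
\beta_Fa_F^2=f\sin^2\vartheta,\qquad-\beta_Ia_I^2=f\cos^2\vartheta,\qquad\beta_ka_k^2=f_k-w_g^2f\sin^2\vartheta\quad(k=g',g'').
\end{equation}
The other free waves have $a_k=a_k^0$, and the other virtual waves have $a_k=0$.

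Put $s=w_g^2f\sin^2\vartheta$. Since $N_k=a_k\pa_{n_k}H$, \eqref{r} gives
\begin{equation}\label{DG}
\cD_g(r)=D-\mathcal G(\vartheta)+O\Big(\frac h{\sin2\vartheta}\Big),\qquad\mathcal G=\frac{dH}{ds}.
\end{equation}
Here $D$ is the signed sum of the four quantities $(h^{-1}E_k-X_k\phi_k^0)/\beta_k$, so that
$$D=-h^{-1}\pa_\sigma\Phi_g\,(1+O(\rho_g))+O(1).$$
The bounds for $D$ hold without the loss $(hw_g)^{-\kappa}$.

By the formula for $H$ in section \ref{s3}, the function $\mathcal G\sin2\vartheta$ is smooth in $\vartheta\in[0,\frac\pi2]$ and in all parameters, including $w_g^2\ge0$. It is positive at $0$ and negative at $\frac\pi2$. On $\Gamma_g$ we have $\pa_\vartheta\mathcal G<0$: this is item 6 if $w_g>0$, while $\mathcal G=c+c'\cot2\vartheta$ with $c'>0$ if $w_g=0$. By compactness, near $\Gamma_g$,
\begin{equation}\label{nondeg}
-\pa_\vartheta\mathcal G\asymp(\sin2\vartheta)^{-2}.
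\end{equation}
Thus $\operatorname{arccot}\mathcal G$ is a smooth diffeomorphism from $[0,\frac\pi2]$ to $[0,\pi]$. Define $\vartheta$ by $\mathcal G(\vartheta)=D$. Since $\pa_\sigma\Phi_g$ has the sign and size of $\sigma-\sigma_g$,
$$\vartheta=\tfrac\pi2\zeta_g+O(h/\rho_g),\qquad\sin2\vartheta\asymp h/\rho_g.$$
At a fixed distance from $\Gamma_g$, we pass to the limiting amplitudes and phases with a cutoff. We take $b=c=0$.

The resulting $\mathcal X$ satisfies the assumptions of Lemma \ref{elem}(b). Indeed, the free amplitudes and $\nabla\phi$ differ from their limits by $O(h/\rho_0)$, which bounds the free $r_k$. The bound on $\cD_g$ is \eqref{DG}. In \eqref{C}, the $\sigma$ components of the upper and lower currents are, by \eqref{mix}, built from the mollified limiting fluxes. Their tangential components differ from the limits by $O(h/\rho_0)$. The limiting currents are divergence free, so $C_l=O(h/\rho)$.

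The lemma yields an admissible $\mathcal X_0$ with $\mathcal F(\mathcal X_0)$ of size $h$. It still satisfies \eqref{mix} near each gate.

\subsection{Iteration}

\begin{lemma}[Approximate inverse]\label{inv}
For $\mathbf f$ of size $1$, there is an admissible $\dot{\mathcal X}$ such that $\mathbf f+D\mathcal F(\mathcal X_0)\dot{\mathcal X}$ has size $h$.
\end{lemma}

\begin{proof}
\step1 Fluxes. Take $\dot a_k=\eta_la_k$ for the waves $k$ of channel $l$. Their combined current in \eqref{C} is $w_l^2(\mathsf j_lY_l+Z_l)$, where $|\mathsf j_l|\asymp1$, $Z_l\sigma=0$ and $Z_l=O(h/\rho_0)$. Their contribution to $\dot C_l$ is therefore
$$(Y_l+\dv Y_l)(2\eta_l\mathsf j_l)+O(h/\rho).$$
Up to $O(h/\rho)$, the only other contributions come from the children of gates having a parent in $l$. These are $O(1/\rho)$. We may thus solve for $\eta_l=O(1)$ successively for $j=J,J-1,\dots,1$, and then for the pumps, with zero data as for $\dot\phi$. This gives $C_l=O(h/\rho)$.

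\step2 Mixing angles. Apply Lemma \ref{elem}(a). Near $\Gamma_g$ we then have $\cD_g(r)=O(\rho_g/h)$. Vary $\vartheta$ in \eqref{mix} at fixed $f,f_{g'},f_{g''}$, by
$$\dot\vartheta=\cD_g(r)/\pa_\vartheta\mathcal G=O(h/\rho_g),$$
cut off at a fixed distance from $\Gamma_g$. The bound comes from \eqref{nondeg}.

Since $r_k(\mathcal X_0)=O(h)$, the change of $\cD_g(r)$ is
$$-\big(\pa_\vartheta\mathcal G+O(\rho_g^2/h)\big)\dot\vartheta+O(\rho_g).$$
Hence the new $\cD_g(r)$ is $O(\rho_g)$. The free $r_k$ change by $O(h/\rho_g)$. So do the $C_l$, because the $\sigma$ components of the currents are unchanged. Lemma \ref{elem}(b) concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onegen}]
Suppose that $h^{-1}(\mathcal X_i-\mathcal X_0)$ is admissible and that $\mathcal F(\mathcal X_i)$ has size $h^{i+1}$. Apply Lemma \ref{inv} to $h^{-i-1}\mathcal F(\mathcal X_i)$, and set $\mathcal X_{i+1}=\mathcal X_i+h^{i+1}\dot{\mathcal X}$. By the multilinear bounds, $\mathcal F(\mathcal X_{i+1})$ has size $h^{i+2}$. Each step creates finitely many harmonics.

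It remains to bound $\tilde r_k$. If $\mathcal F$ has size $\lambda$, then \eqref{MR} gives
$$\sum_kk_l\frac{w_k^2}{w_l^2}a_k\tilde r_k=O(\lambda/\rho),\qquad S_g=O(\lambda/\rho).$$
At $\mathcal X_0$ this linear system has an $O(1)$ inverse. Indeed, $S_g$ gives the virtual $\tilde r_k$. In a layer, $S_g$ and $a_F\tilde r_F-a_I\tilde r_I$ give both children. The remaining equations give the other free waves. Since $a-a(\mathcal X_0)=O(h)$, finitely many substitutions yield $\tilde r_k=O(\lambda/\rho)$. We stop at $\lambda=h^{M+1}$. The assertions on supports follow from the factors $w_m$ and item 8.
\end{proof}

\section{The approximate blow up solution}\label{s5}

In the physical variables, we translate $y_\infty$ to the origin. Define $a>0$ by $\omega^a=\tau\mu^2$, and let
$$\Xi(t,y)=\Xi_0(|y|^a/|t|),\qquad\delta(t)=\sum_{j\ge0}\delta_j\chi_0(2^j|t|),\qquad\nu=\frac{2\log\mu}{\log\tau}.$$
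Here $\Xi_0\in[0,1]$ is the square of a smooth function, equals $1$ on $[0,1]$ and vanishes beyond $2$. The bump $\chi_0\in[0,1]$ equals $1$ on $[1,2]$ and is supported in $(\frac12,4)$.

\begin{proposition}\label{approx}
There are $T_0,C>0$ such that for every sequence $\delta_j\in[0,1]$ there is a smooth $U$ on $[-T_0,0)\times\R^d$, supported in $|z|<1$, with
\begin{equation}\label{U}
i\pa_tU+\tfrac12\Delta U=\cN(U)+\delta\,\Xi\,|U|^{p-3}U+f,\qquad\|f(t)\|_{H^k}\le C_{k,m}|t|^m\quad\forall k,m,
\end{equation}
\begin{equation}\label{Ub}
|\pa_{t,z}^\alpha U|\le C_\alpha|t|^{-C(1+|\alpha|)},\qquad|U|^{p-1}\le C|y|^{-a},\qquad\|U(t)\|_{L^\infty}\asymp|t|^{-\frac{1+\nu}{p-1}}.
\end{equation}
All derivatives of $U$ are bounded away from $z=0$. No constant depends on $(\delta_j)$.
\end{proposition}

\begin{proof}
\step1 The generations. In the variables of generation $n$, the additional term corresponds to
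$$\gamma=\Lambda^{-2n}\delta(\tau^nt)\,\Xi_0\big(h^2|y-y_\infty|^a/|t|\big).$$
Near the tubes $|y-y_\infty|\asymp1$, so $\gamma=0$ for $|t|\le ch^2$. Since $\Lambda^{-2}\le\mu$ for large $K$, \eqref{gamma} holds uniformly in $(\delta_j)$.

We apply Proposition \ref{onegen} with an order $M$ tending to infinity sufficiently slowly with $n$. We obtain $u_n$ with $|u_n|\le C$, with $|\pa^\alpha u_n|\le C_\alpha h^{-C(1+|\alpha|)}$, and with error $O(h^\infty)$ in every $C^k$.

\step2 Matching. By item 8, for $t\ge-\tau$ the function $u_n$ splits into an output part in $y\cdot e>3$ and a remnant in $y\cdot e<2$. Write the output part in the variables of generation $n+1$. By item 7 and \eqref{data}, it has the same carriers as $u_{n+1}$, and the same amplitudes $A_{P^\pm}$ at $t=-1$. Both families of amplitudes satisfy $\cE_m=O(h^\infty)$.

Now $h\cE_m+h^3\varepsilon^{-1}R_mA_m$ is a polynomial with bounded coefficients in the $(h^3\pa)^\alpha A$ and their conjugates. Suppose that all such derivatives of the difference of the two families are $O(h^\kappa)$ at $t=-1$. For $m\ne P^\pm$, the equation improves this to $O(h^{\kappa+3})$. For $m=P^\pm$, the spatial derivatives of the difference vanish, and the equation gives $O(h^{\kappa+3})$ for the time derivatives, by induction on their order.

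The difference is thus $O(h^\infty)$ with all its derivatives at $t=-1$. By Taylor's formula, this remains true on $[-1,-1+h^4]$. We pass from the output part to $u_{n+1}$ on this interval with a cutoff in time, at the cost of an error $O(h^\infty)$.

\step3 Summation. Each remnant is kept until $t=0$. We apply Lemma \ref{flat} to it in the physical variables, with time reversed and $N=h^{-C}$. Its error becomes $O((h|t|)^\infty)$.

Let $U$ be the sum of all the pieces, starting from a large generation. At each time the pieces have disjoint supports, because the later generations lie in $|y-4e|\le10\omega$ in the variables of an earlier one. The errors therefore add, and \eqref{U} follows.

Piece $n$ has size $O(\Lambda^n)$ and is supported in $|y|\lesssim\omega^n$, $|x|\lesssim(\tau K)^n$. This gives the upper bounds and the regularity away from the origin. On $[-1,-\tau]$, the function $u_n$ has bounded support and almost conserved mass $\gtrsim1$, so $\|u_n(t)\|_{L^\infty}\gtrsim1$. Finally, $\Lambda^{p-1}=\tau^{-(1+\nu)}$.
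\end{proof}

\section{Control of the instabilities and proof of Theorem \ref{main}}\label{s6}

We replace $U(t)$ by $\overline{U(-t)}$, so that the singularity is at $t=0^+$. The linearization of $\cN$ is
\begin{equation}\label{lin}
\cN'(U)w=|U|^{p-1}w+(p-1)\re(\overline Uw)\,|U|^{p-3}U.
\end{equation}
A fast pulse $v$ crossing $U$ contributes on average $\ell(\ell-1)|v|^2|U|^{p-3}U$. We use such pulses both to supply the term $\delta\,\Xi|U|^{p-3}U$ in \eqref{U} and to cancel the second term of \eqref{lin}. The role of $\delta$ is to make the required intensity positive.

\subsection{Parameters}
Let $\mathcal I_n=[2^{-n},2^{1-n}]$ for $n\ge n_0$. Choose integers $q_0\ll q_1\ll\dots\ll q_4$, in this order, depending only on $d,p$ and the exponents in Proposition \ref{approx}. On $\mathcal I_n$ put
$$N_i=2^{nq_i},\qquad L=N_4.$$
Derivatives of order $k$ of $U$ and $\sqrt\Xi$ are $O_k(N_0^{k+1})$ there. Exponents $C$ below depend only on $d$ and $p$.

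We take $\delta_n=2^{-nM_n}$ and $k_n=\lfloor\sqrt{M_n}\rfloor$. The integers $M_n\ge M_*\gg q_4^2$ increase to infinity by steps of at most one, as slowly as we need. For $n_0$ large,
$$\delta_n\le\delta(t)\le N_0\delta_n\quad\text{on }\mathcal I_n,\qquad\delta_n\le2^{-M_n}\delta_{n-1}.$$
We use the norms
$$\|w\|_n^2=\sum_{|\alpha|\le k_n}L^{-2|\alpha|}\|\pa^\alpha w\|_{L^2}^2.$$
By slow growth of $M_n$, constants depending on $k_n$ may be assumed to be at most $2^{n/2}$.

Split $\mathcal I_n$ into {\em cycles} of length $N_3^{-1}$. Let $Z_n$ be the number of $\mathbf k\in\mathbb Z^d$ with $|\mathbf k|\le N_1$. Split each cycle into $Z_n$ equal parts, one for each $\mathbf k$. The part with index $i$ has midpoint $t_i$, frequency $\mathbf k_i$ and a complex parameter $c_i$ with
\begin{equation}\label{disc}
|c_i|\le\delta_n/(2Z_n).
\end{equation}
On each cycle, set $W^c=\sum_i\re(c_ie^{i\mathbf k_i\cdot z})$, summed over the parts of that cycle. We fix $n_1>n_0$, use only $n_0\le n\le n_1$, and put $T=2^{1-n_0}$.

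\subsection{The pulses}

\begin{lemma}[Realization of the control]\label{pulses}
The sequence $M_n$ can be chosen so that the following holds. For $c$ satisfying \eqref{disc} there is $v$ on $[2^{-n_1},T]$, depending continuously on $c$ and bounded in $\mathcal S$ uniformly in $t,c,n_1$, with
\begin{equation}\label{v}
(i\pa_t+\tfrac12\Delta)(U+v)=\cN(U+v)-W^c\,\Xi\,|U|^{p-3}U+\mathsf e,\qquad\int_{\mathcal I_n}\|\mathsf e\|_n\,dt\le\delta_nN_3^{-1/2}.
\end{equation}
On $\mathcal I_n$, the functions $L^{-|\alpha|}\pa^\alpha v$ with $|\alpha|\le k_n$ are bounded by $C_{k_n}$ on $\R^d$, and by $\delta_n^{1/2}L^C$ on the unit ball.
\end{lemma}

\begin{proof}
\step1 Crossing the unit ball. Let $\mathbf e_i'\in\R^2$ be a unit vector orthogonal to the $x$ component of $\mathbf k_i$. Put
$$\alpha_i=(t_i/2)^{q_3}\le N_3^{-1},\qquad\mathbf e_i=\Big(\sqrt{1-\alpha_i^2}\,\mathbf e_i',\ \alpha_ie\Big),\qquad\Psi_i=L\mathbf e_i\cdot z-\tfrac12L^2t.$$
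Take real $\chi_1\in C_c^\infty(-1,1)$ with $\int\chi_1^2=1$, and a bump $\chi_2$ equal to $1$ on $|z|\le2$ and supported in $|z|<3$. Define
$$a_i(z)=\Big(\frac{L\,\Xi(t_i,y)}{\ell(\ell-1)N_3}\Big)^{\frac12}\chi_1(\mathbf e_i\cdot z)\chi_2(z)\Big(\frac{\delta(t_i)}{Z_n}+\re(c_ie^{i\mathbf k_i\cdot z})\Big)^{\frac12},$$
and $a_i^0(t,z)=a_i(z-L(t-t_i)\mathbf e_i)$. Up to the tilt $\alpha_i$, both $\Xi$ and $e^{i\mathbf k_i\cdot z}$ are constant in the direction $\mathbf e_i$. Hence, on the unit ball,
\begin{equation}\label{xray}
\ell(\ell-1)N_3\int|a_i^0|^2dt=\Xi(t_i,y)\Big(\frac{\delta(t_i)}{Z_n}+\re(c_ie^{i\mathbf k_i\cdot z})\Big)+O\Big(\frac{\delta_nN_1^C}{N_3}\Big).
\end{equation}
Here and in step 4, the bounds also hold after applying $(\pa_z/L)^\alpha$ with $|\alpha|\le k_n$.

In the window $|t-t_i|\le10/L$, we solve $(i\pa_t+\frac12\Delta)v_i=\cN'(U)v_i$ approximately. Write $\cN'(U)v=G_1v+G_2\overline v$ and $v_i=Ae^{i\Psi_i}+A'e^{-i\Psi_i}$. The equations are
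\begin{align*}
i(\pa_t+L\mathbf e_i\cdot\nabla)A&=-\tfrac12\Delta A+G_1A+G_2\overline{A'},\\
L^2A'&=i(\pa_t-L\mathbf e_i\cdot\nabla)A'+\tfrac12\Delta A'-G_1A'-G_2\overline A.
\end{align*}
In the time variable $L(t-t_i)$, they have a power series solution in $L^{-1}$ which starts with $(a_i^0,0)$. Each order gains $N_1^C/L$, and all terms are supported in $|z-L(t-t_i)\mathbf e_i|\le3$. We truncate at an order growing slowly with $n$. The error is $O(L^{-\infty})$ in every $H^k$.

\step2 Outside the window. At the two ends of the window, $v_i$ is supported outside the unit ball. We continue it in both directions by solving \eqref{nls2}, which is possible since it is small in $H^d$. In the Galilean frame of the pulse, its $H^k$ norms are $O_k(N_2^{k+1})$. By Lemma \ref{loc}, we can cut it off to
\begin{equation}\label{cone}
|z-L(t-t_i)\mathbf e_i|\le4+N_2^2|t-t_i|
\end{equation}
with error $O(L^{-\infty})$. We then apply Lemma \ref{flat} at $t=0$ with $N=L$, which enlarges the support by at most $2$.

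We obtain $v_i$ on $[0,T]$, with
$$\|v_i\|_{H^k}\le C_k\delta_n^{1/2}L^{k+1}.$$
It solves the linearized equation in the window, and \eqref{nls2} outside it, up to an error $f_i$ with $\|f_i(t)\|_{H^k}\le C_{k,m}(2^{-n}t)^m$.

These constants and the truncation orders do not depend on $(M_n)$, and neither do the constants in \eqref{U}. We can therefore {\em now} choose $M_n$ so slowly increasing, and $n_0$ so large, that
$$\Big\|f+\sum_if_i\Big\|_n\le\delta_n/N_3\quad\text{on }\mathcal I_n.$$

\step3 The pulses never meet. Let $t_i<t_j$, and let $N_2,N_3,L$ refer to the interval containing $t_j$. Then $t_j-t_i\ge N_3^{-2}$ and $\alpha_j-\alpha_i\ge N_3^{-3}$. Suppose that both pulses contain $(t,z)$. One of $|t-t_i|$, $|t-t_j|$ is at least $\frac12N_3^{-2}$, so $|z|\gtrsim L/N_3^2$. By \eqref{cone}, both $\alpha_i$ and $\alpha_j$ then equal $|y\cdot e|/|z|+O(N_3^2/L)$. This is a contradiction.

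\step4 Nonlinear terms in the windows. By step 3, the only remaining errors are the terms of $\cN(U+v_i)$ of degree at least two in $v_i$, during its window. Those of degree at least three are $O(\delta_n^{3/2}L^C)$. The quadratic terms are
$$\ell(\ell-1)|a_i^0|^2|U|^{p-3}U+B_+e^{2i\Psi_i}+B_-e^{-2i\Psi_i}+O(\delta_nN_1^C).$$
The functions $B_\pm=O(\delta_nLN_1^C)$ are products of $(a_i^0)^2$ and powers of $U,\overline U$. They vanish near the ends of the window. The corrector
$$-L^{-2}\big(B_+e^{2i\Psi_i}+\tfrac13B_-e^{-2i\Psi_i}\big)$$
accounts for them up to $O(\delta_nN_1^C)$. The windows have total length $O(N_3^2/L)$, so these errors are acceptable.

It remains to compare the averaged term with the desired one. On a cycle, put
$$G=\Big(\ell(\ell-1)\sum_i|a_i^0|^2-(\delta+W^c)\,\Xi\Big)|U|^{p-3}U.$$
By \eqref{xray} and the bounds on the time derivatives of $U,\delta,\Xi$, its mean $\overline G$ over the cycle is $O(\delta_nN_1^C/N_3)$. The corrector $-i\int(G-\overline G)\,dt$, integrated from the start of the cycle, has the same size and vanishes at both ends. It accounts for $G$ up to $O(\delta_nN_1^C/N_3)$.

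Let $v$ be the sum of all pulses and correctors. The correctors change the nonlinearity by $O(\delta_nN_1^C/N_3)$, and \eqref{v} follows. There are at most $N_3^2$ pulses attached to $\mathcal I_n$, all supported in $|z|\le2L$. Since $M_n\to\infty$ and $k_n\ll M_n$, the stated bounds on $v$ hold. Every operation is continuous in $c$.
\end{proof}

\subsection{The feedback estimate}
Let $\Pi$ be the truncation to $|\mathbf k|\le N_1$ of Fourier series on $[-\pi,\pi]^d$. Let $\underline t$ be the start of the cycle containing $t$. Given $w$, set
$$\mathsf r=\re(\overline Uw),\qquad W[w](t)=-(p-1)\Pi\mathsf r(\underline t).$$
For $c$ satisfying \eqref{disc}, we solve one cycle after another
\begin{equation}\label{w}
(i\pa_t+\tfrac12\Delta)w=\cN(U+v+w)-\cN(U+v)+W[w]\,\Xi\,|U|^{p-3}U-\mathsf e,\qquad w(2^{-n_1})=0.
\end{equation}

\begin{lemma}[Bootstrap]\label{boot}
For $M_*$ and $n_0$ large, $w$ exists up to time $T$, and $\|w\|_n\le\epsilon_n:=\delta_n/N_2$ on $\mathcal I_n$.
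\end{lemma}

\begin{proof}
Assume the bound on an initial part of $\mathcal I_n$. All time integrals are over this part. By \eqref{lin}, the right hand side of \eqref{w} is
\begin{equation}\label{split}
|U|^{p-1}w+(p-1)|U|^{p-3}U\Big[(1-\Xi)\mathsf r+\Xi(1-\Pi)\mathsf r+\Xi\,\Pi\big(\mathsf r(t)-\mathsf r(\underline t)\big)\Big]+\mathsf R.
\end{equation}
The remainder consists of $\mathsf e$, of terms containing both $v$ and $w$, and of terms at least quadratic in $w$. By Lemma \ref{pulses} and Sobolev embedding,
$$\int\|\mathsf R\|_n\le\delta_nN_3^{-1/2}+\big(C_{k_n}2^{-n}+\delta_n^{1/2}L^C\big)\epsilon_n=o(\epsilon_n).$$
In particular, the whole of \eqref{split} has time integral $O(N_0^C\epsilon_n)$ in $\|\cdot\|_n$.

We use the local smoothing estimate \cite{CS}: for $\chi\in C_c^\infty(\R^d)$, on time intervals of length at most $1$,
$$\|\chi w\|_{L^2_tH^{1/2}}\lesssim\|w\|_{L^\infty_tL^2}+\|(i\pa_t+\tfrac12\Delta)w\|_{L^1_tL^2}.$$
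We apply it to each $(\pa/L)^\alpha w$. The term with $(1-\Pi)\mathsf r$ then has integral $O(N_0^CN_1^{-1/2}\epsilon_n)$.

By the equation, $\Pi\pa_t\mathsf r$ has integral $O(N_1^C\epsilon_n)$ in the corresponding norm on the cube. The term with $\mathsf r(t)-\mathsf r(\underline t)$ thus has integral $O(N_1^CN_3^{-1}\epsilon_n)$.

Where $\Xi\ne1$, we have $|y|^a\ge t$, so $|U|^{p-1}\le C/t$ by \eqref{Ub}. The first term of \eqref{split} is a real potential. Commutators of these coefficients with $(\pa/L)^\alpha$ are $O(N_0^C/L)$. The energy estimate gives
$$\|w(t)\|_n\le C_0\big(\|w(2^{-n})\|_n+o(\epsilon_n)\big),$$
with $C_0$ independent of $k_n$.

The datum vanishes if $n=n_1$. Otherwise the bound on $\mathcal I_{n+1}$ gives
$$\|w(2^{-n})\|_n\le2^{q_4k_n}\epsilon_{n+1}\le2^{q_4k_n-M_n}\epsilon_n\le\frac{\epsilon_n}{4C_0}.$$
The assumed bound is therefore strictly improved.
\end{proof}

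\subsection{Proof of Theorem \ref{main}}

\step1 Exact solutions. Write $W[w]=W^{c'}$, where the $c_i'$ are the Fourier coefficients of $W[w]$ on each cycle. By Lemma \ref{boot},
$$|c_i'|\le N_0^C\delta_n/N_2\le\delta_n/(2Z_n).$$
So $c\mapsto c'$ is a continuous map of a finite product of discs to itself. By Brouwer's theorem it has a fixed point. For this $c$, adding \eqref{v} and \eqref{w} shows that
$$u^{(n_1)}=U+v+w$$
solves \eqref{nls2} on $[2^{-n_1},T]$.

\step2 Uniform bounds. Fix $k$. On the intervals where $k_n\ge k$, we have $\|w\|_{H^k}\lesssim L^k\delta_n\le1$. The remaining intervals stay away from $t=0$. There $u^{(n_1)}$ is uniformly bounded, so its $H^k$ norm propagates. Hence $\tilde u=u^{(n_1)}-U$ is bounded in every $H^k$, uniformly in $t$ and $n_1$.

On the unit ball, $\tilde u=O(t^\infty)$. Thus $\tilde u$ solves \eqref{nls2} with a bounded source supported in that ball. Its value at $t=2^{-n_1}$ is bounded in $\mathcal S$. We apply Gronwall's lemma to $\|\langle z\rangle^m\tilde u\|_{L^2}^2$, using
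$$\|\langle z\rangle^{m-1}\nabla\tilde u\|_{L^2}\lesssim\|\langle z\rangle^m\tilde u\|_{L^2}+\|\tilde u\|_{H^m}.$$
It follows that $\tilde u$ is uniformly bounded in $\mathcal S$.

\step3 Conclusion. Let $n_1\to\infty$. By Ascoli's theorem, a subsequence converges to a solution $u\in C((0,T],\mathcal S)$ of \eqref{nls2}, with $u-U$ bounded in $\mathcal S$. Then $\overline{u(T-t)}$ has Schwartz data. By Proposition \ref{approx}, it satisfies \eqref{rate} and stays regular away from the origin.

Finally, $\tau$ is fixed and only finitely many $\mu$ are excluded. Hence $\nu=2\log\mu/\log\tau$ takes every sufficiently small positive value.\qed

\appendix
\section{Localization and flattening of errors}

\begin{lemma}\label{loc}
Let $v$ solve \eqref{nls2} on an interval containing $t_1$, with $\|v(t)\|_{H^k}\le C_kN^{k+1}$ for all $k$. Let $v(t_1)$ be supported in $S$. Then for $r\ge1/N$ and all $k,m$,
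$$\|v(t)\|_{H^k(\operatorname{dist}(\cdot,S)>r)}\le C_{k,m}N^{k+1}\Big(\frac{N|t-t_1|}r\Big)^m.$$
\end{lemma}

\begin{proof}
We may assume $X=N|t-t_1|/r\le1$. Suppose that between $t_1$ and $t$, the $L^2$ norm of $v$ outside the $r'$ neighborhood of $S$ is $O(NX^b)$. This holds for $b=0$. By interpolation with a high Sobolev norm, the $L^2$ norm of $\nabla v$ outside the $r'+cr$ neighborhood is $O_c(N^2X^{b-1/2})$. The local mass identity
$$\pa_t|v|^2+\nabla\cdot\im(\overline v\nabla v)=0$$
then bounds the mass outside the $r'+2cr$ neighborhood by $O_c(N^2X^{2b+1/2})$. Thus $b$ improves by $\frac14$. We iterate with $c$ small, and interpolate once more for $k>0$.
\end{proof}

\begin{lemma}\label{flat}
Let $v=v_N$ be smooth on $[0,1/N]\times\R^d$, with $\|\pa_{t,z}^\alpha v(t)\|_{L^2}\le C_\alpha N^{|\alpha|+1}$. Assume that it solves \eqref{nls2} up to $O(N^{-\infty})$ in every $H^k$. Then $v$ can be modified by $O(N^{-\infty})$, for $t\le1/(2N)$, so that its error is $O((t/N)^\infty)$ in every $H^k$. The support grows only within distance $1/N$ of $\operatorname{supp}v(0)$. Derivatives of order $k$ remain $O_k(N^{C(k+1)})$.
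\end{lemma}

\begin{proof}
Let $s=N^{-C_1}$ with $C_1=C_1(d,p)\ge6$ large. The solution $\tilde v$ of \eqref{nls2} with data $v(0)$ exists on $[0,2s]$ with comparable Sobolev bounds. The energy estimate gives $\tilde v-v=O(N^{-\infty})$ there.

Let $\chi$ equal $1$ within distance $1/(2N)$ of $\operatorname{supp}v(0)$, and vanish beyond distance $1/N$. Let $\zeta_0=1$ on $[0,1]$ and $\zeta_0=0$ beyond $2$. Replace $v$ by
$$v+\zeta_0(t/s)(\chi\tilde v-v).$$
For $t\le s$, the error comes only from $\chi$. By Lemma \ref{loc} it is $O_{k,m}(N^{C(k+1)}(N^2t)^m)$, and $N^2t\le(t/N)^{1/2}$. For $t\ge s$, the error is $O(N^{-\infty})$, which is also $O((t/N)^\infty)$.
\end{proof}

\end{document}
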